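\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notat}[thm]{Notation}
\newtheorem{ex}[thm]{Example}
\newtheorem{ctn}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\tA}{\widetilde{A}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
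\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\pr}{pr}

\begin{document}
\title[Selmer groups of arbitrary twistable modules]{The distribution of Selmer groups of arbitrary twistable modules, and ranks in $\ell$-extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given any twistable module over a number field, we prove that each possibility for its Selmer ranks up to a given level occurs with a natural density in its twist family. Smith proved this under conditions on the submodules, automorphisms and self-duality of the module; we need none of them. Our method also allows the twisting group to be any finite $\ell$-group $\Phi$. For every abelian variety over a number field, it shows that in $100\%$ of the $\Phi$-extensions disjoint from the $\ell$-cyclotomic tower, the rank grows only through symplectic constituents, each contributing at most once. For odd $\ell$, there are no new points.
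\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Smith's papers \cite{Smi1, Smi2} find the distribution of $\ell^\infty$-Selmer groups in the cyclic twist family of a Galois module, provided the module passes a list of tests. The purpose of this paper is to treat the modules that fail them. We also replace the cyclic twisting group by an arbitrary $\ell$-group in the application to ranks. Both results come from one counting statement, Theorem \ref{thm:count}. We describe its consequences first.

\subsection{Selmer groups of twistable modules}
Fix a number field $F$, a prime $\ell$, and a root of unity $\xi \ne 1$ of $\ell$-power order, and put $\omega = \xi - 1$. Take $N$ to be a twistable module with local conditions \cite[Definitions 4.1 and 4.3]{Smi1}. So $N$ is a cofree $\Z_\ell[\xi]$-module of finite corank with a commuting action of $G_F$, unramified outside a finite set $\Sigma_0$ that contains the places over $\ell\infty$. We write $r_{\omega^k}(N^\chi)$ for the Selmer ranks of its twist by $\chi\colon G_F \to \langle\xi\rangle$.

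As in \cite{Smi2}, call $\chi$ \emph{admissible} if every inertia group outside $\Sigma_0$ has trivial or full image. Its \emph{height} is the norm of the product of the primes $p \notin \Sigma_0$ where it ramifies. It is \emph{favored} if, with the product over the same primes,
\begin{equation}\label{eq:fav}
\prod_p \frac{\# H^0(F_p, (N/T)[\omega])}{\# H^0(F_p, N[\omega])} \le 1 \quad\text{for every submodule } T \subseteq N[\omega].
\end{equation}
Take $\X$ to be the set of admissible twists that agree with a given one at the places in $\Sigma_0$, ordered by height.

\begin{thm}\label{thm:dist}
The following hold for every twistable module $N$.
\begin{enumerate}
\item Given $k \ge 1$ and integers $r_1, \dots, r_k$, the set of $\chi \in \X$ with $r_{\omega^j}(N^\chi) = r_j$ for all $j \le k$ has a natural density. For fixed $k$, these densities sum to the density of the favored twists.
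\item If the favored twists have positive density, then all mixed moments of the numbers $\#\Sel^{\omega^j} N^\chi$ over the favored twists converge. The limits are computed by \eqref{eq:cE}.
\item Suppose $N = A[\ell^\infty]$, with its usual local conditions, for an abelian variety $A/F$ with an action of $\Z[\xi]$. Then (1) also holds for $k = \infty$.
\end{enumerate}
\end{thm}

Part (3) applies to the quadratic twists of every abelian variety.

The main theorem of \cite{Smi1}, Theorem 4.18, is applied to natural families in \cite[Theorem 2.14]{Smi2}. There $N[\omega]$ may have no proper nonzero cofavored submodule, no extra automorphism commuting with the connecting maps, and no universal Selmer element. Moreover, if $N[\omega]$ has self-dual structure, then $\xi$ must be $-1$ and $N$ must be alternating. Outside these hypotheses, the distribution of $2$-Selmer ranks has been found for the remaining elliptic curves over $\Q$ \cite{Smi3} and for certain abelian varieties with extra endomorphisms \cite{BFM}.

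\begin{rmk}
Under his hypotheses, Smith identifies the limit as a Markov chain and gives a rate of convergence. We give no rate, and we describe the limit only through moments; by \cite{Smi3}, the law depends on $N$ already for elliptic curves over $\Q$. We do not prove (3) for general $N$.
\end{rmk}

\subsection{Ranks of abelian varieties in $\ell$-extensions}
By \cite[Theorem 1.2]{Smi1} and \cite{Smi3}, $100\%$ of the quadratic twists of an elliptic curve over $\Q$ have $2^\infty$-Selmer corank at most $1$. We extend this bound as follows.

Take $A/F$ to be an abelian variety and $\Phi \ne 1$ to be a finite $\ell$-group. Consider the $\Phi$-extensions $L/F$ that are linearly disjoint from $F(\mu_{\ell^\infty})$, ordered by the norm of the product of their ramified primes. Decompose $V_\ell A \otimes \overline{\Q}_\ell$ into irreducible representations $V_i$. Given an irreducible $\overline{\Q}_\ell$-representation $\rho$ of $\Phi$, take $s(A, \rho)$ to be the number of $i$ for which $V_i \otimes \rho$ has a nonzero $G_F \times \Phi$-equivariant alternating form valued in $\overline{\Q}_\ell(1)$.

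\begin{thm}\label{thm:rank}
For $100\%$ of these $L$, every nontrivial irreducible $\rho$ has multiplicity at most $s(A, \rho)$ in $\Hom(\Q_\ell/\Z_\ell, \Sel^{\ell^\infty}(A/L)) \otimes \overline{\Q}_\ell$, and hence in $A(L) \otimes \overline{\Q}_\ell$.
\end{thm}

The constituents counted by $s(A, \rho)$ are those for which a root number can be expected to force positive rank. For an elliptic curve, $s(A, \rho)$ is at most $1$, and it is $0$ unless $\rho$ is orthogonal.

\begin{cor}\label{cor:odd}
If $\ell$ is odd, then $A(L) = A(F)$ for $100\%$ of these $L$.
\end{cor}

For simple $A$ with all endomorphisms defined over $F$, Mazur and Rubin \cite{MR} found infinitely many cyclic $\ell$-extensions without new points when $\ell$ lies in a set of positive density. For elliptic curves with large mod $\ell$ image, Keliher and Park \cite{KP} showed under the extended Riemann hypothesis that the rank does not grow in a positive proportion of cyclic extensions of odd degree $\ell$.

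\subsection{An overview of the method}
A twist together with a Selmer element is a homomorphism from $G_F$ to a finite group, so moments of Selmer groups count solutions of embedding problems with $\ell$-group kernel. Theorem \ref{thm:count} evaluates these counts. Its main term is a Brauer--Manin sum of the kind predicted by Loughran and Santens \cite{LS}. For the existence of solvable extensions with prescribed local behavior, see Demeio \cite{De}.

To prove it, we give Galois groups with restricted ramification presentations resembling those of link groups, in which the relators satisfy one identity. We then show that, as the ramified primes vary in a grid, the presentation behaves like a uniformly random solution of this identity. The picture goes back to Boston and Ellenberg \cite{BE}; compare the work of Sawin and Wood on $3$-manifolds \cite{SW}. The cancellation comes from Smith's idea that differencing across a grid turns a higher symbol into a Frobenius element. We exploit it by Cauchy--Schwarz, in the spirit of \cite{KS}.

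The moments of $\#\Sel$ can grow too fast to determine a distribution. As in \cite{Smi3} and \cite{SW}, we use refined moments and supplement them with parity information.

\subsection{The organization of this paper}
Section \ref{sec:count} states the counting theorem, and Section \ref{sec:sel} deduces the results above from it. Section \ref{sec:pres} constructs the presentations, Section \ref{sec:equi} proves their equidistribution, and Section \ref{sec:grid} proves the counting theorem.

\section{Notation}\label{sec:not}
Subgroups are closed, maps are continuous, and finite modules are $\ell$-primary. We write $\mu = \mu_{\ell^\infty}$, $A^\vee = \Hom(A, \mu)$, ${}^g x = gxg^{-1}$, $[g, x] = {}^gx\, x^{-1}$, and $e(t) = \exp(2\pi i t)$. The $\ell$-adic cyclotomic character is $\kappa$. We fix a generator of $\Z_\ell(1)$. It identifies $\mu$ with $\Q_\ell/\Z_\ell$ as a group, and it picks out a \emph{standard generator} of the pro-$\ell$ inertia group at each prime of $\overline{F}$ not over $\ell$.

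Take $P$ to be a profinite group on which $\kappa$ is defined. For $y \in P$ and a pro-$\ell$ element $x$ of $\ker\kappa$, put
\[y \star x = y\, x^{1/\kappa(y)} y^{-1}, \qquad r(x, y) = (y \star x)\,x^{-1}.\]
The kernel of $\kappa\colon \Z_\ell[[P]] \to \Z_\ell$ is denoted by $I$. For a normal pro-$\ell$ subgroup $B \subseteq \ker\kappa$, we define $IB$ so that $B/IB$ is the largest abelian quotient of $B$ on which $P$ acts through $\kappa$. It is dual to the group of equivariant homomorphisms $B \to \mu$.

Throughout, $K/F$ is a finite Galois extension with group $\Gamma$ that contains $\mu_{2\ell}$ and is unramified outside $\Sigma_0$. For finite $\Sigma \supseteq \Sigma_0$, take $\Pi_\Sigma$ to be the Galois group over $F$ of the maximal pro-$\ell$ extension of $K$ unramified outside $\Sigma$. It is finitely generated. Take $G_v$ to be the Galois group over $F_v$ of the maximal pro-$\ell$ extension of $KF_v$. These groups have the same cohomology as $G_{F, \Sigma}$ and $G_{F_v}$ \cite[\S\S VII.5, X.4]{NSW}, so duality and the Euler characteristic formulas apply to them. In particular, $H^3(\Pi_\Sigma, \mu) = \bigoplus_{v \text{ real}} H^3(G_v, \mu) = 0$.

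A \emph{$\Gamma$-group} is a profinite group with a homomorphism to $\Gamma$ whose kernel is pro-$\ell$. Free groups and coproducts are formed in this category. Call a $\Gamma$-group \emph{projective} if $\mathrm{cd}_\ell \le 1$. Every $\Gamma$-group has a unique projective Frattini cover with pro-$\ell$ kernel \cite[Chapter 22]{FJ}. Suppose a projective $P$ maps onto $\Gamma$ and has $\#Z^1(P, A) = |A|^n$ for all simple $A$, where $n \ge |\Gamma|$. Then $P$ is free of rank $n$, since it and the free group are projective Frattini covers of the same split extension of $\Gamma$ by a semisimple module. Any $n$ generators of $P$ form a basis, and $I$ is a free right module of rank $n$.

\section{Counting lifts}\label{sec:count}
\begin{defn}
Take $E \to \Gamma$ to be a surjection of finite groups whose kernel $G$ is an $\ell$-group, and assume $\mu_{|G|} \subset K$. A \emph{lift} is a homomorphism $G_F \to E$ over $\Gamma$, and local lifts are defined in the same way.

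A \emph{type} $\tau$ is a class of pairs $(x, y) \in G \times E$ with $y \star x = x \ne 1$, under the moves $(x, y) \mapsto (g \star x, {}^g y)$ and $(x, y) \mapsto (x, yx)$. A ramified local lift at $p \notin \Sigma_0$ has a type, given by the images of the standard generator and of Frobenius. Put $m_p(\tau) = |G|^{-1}\#\{\text{local lifts at } p \text{ of type } \tau\}$. This depends only on the Frobenius class of $p$ in $\Gamma$, and its mean is $|\tau|/|E|$.

The \emph{profile} $\bn = (n_\tau)$ of a lift records how many primes outside $\Sigma_0$ have each type. Its \emph{height} is the norm of the product of these primes. Fix a $G$-conjugacy class $\zeta_v$ of local lifts for each $v \in \Sigma_0$. Take $\mathcal{L}_H(\bn, \zeta)$ to be the number of surjective lifts of height at most $H$ with profile $\bn$ and these local classes. Finally, put
\[\mathcal{M}_H(\bn) = \sum_{\mathfrak{n}, (\tau_p)} \prod_{p \mid \mathfrak{n}} m_p(\tau_p),\]
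summed over squarefree ideals $\mathfrak{n}$ prime to $\Sigma_0$ of norm at most $H$ and assignments of types with profile $\bn$.
\end{defn}

\begin{defn}\label{defn:Br}
Put $\cE = E \times_\Gamma G_F$, which contains $G \times G_K$. A class $b \in H^2(\cE, \mu)$ gives an extension of $\cE$ by $\mu$. For $x \in G$ and $y \in \cE$ with $y \star x = x$, evaluating $r$ on preimages of $x$ and $y$ gives an element $r_b(x, y) \in \mu$. It is additive in $y$. It is additive in $x$ for $y \in G_K$, since raising to the power $|G|$ is a homomorphism on a central extension of $G$.

Take $\Br_E \subseteq H^2(\cE, \mu)/H^2(G_F, \mu)$ to be the group of classes with $r_b(G \times G_K) = 0$. It is finite, as its classes that are trivial on $G$ embed in $H^1(\Gamma, \Hom(G, \mu))$. For $b \in \Br_E$, the element $r_b(x, y)$ depends only on the type of $(x, y)$, and we call it $b(\tau)$.

Take $\phi_v$ to be a local lift at $v \notin \Sigma_0$. Then $\inv_v \phi_v^* b$ equals $b(\tau)$, or $0$ in the unramified case, plus a constant depending only on $v$. Indeed, the invariant is computed by the relator $r$ (Section \ref{ssec:local}), and the inertia generator is the product of its components in $G$ and $G_K$, the second of which centralizes the preimage of $G$. We adjust $b$ by $H^2(G_F, \mu)$ to make these constants zero, and we put $b(\zeta) = \sum_{v \in \Sigma_0} \inv_v \zeta_v^* b$.
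\end{defn}

\begin{thm}\label{thm:count}
Take $\mathcal{T}$ to be a set of types whose first coordinates generate $G \ne 1$. Choose weights $w_\tau > 0$, and put $\alpha = \sum_{\tau \in \mathcal{T}} w_\tau |\tau|/|E|$ and
\[\beta(\bn, \zeta) = |IG| \prod_{v \in \Sigma_0} \frac{|\zeta_v|}{|G|} \sum_{b \in \Br_E} e\Big(b(\zeta) + \sum_\tau n_\tau b(\tau)\Big).\]
Then there is $c > 0$ such that
\[\sum_{\bn \in \Z_{\ge 0}^{\mathcal{T}}} w^{\bn} \big|\mathcal{L}_H(\bn, \zeta) - \beta(\bn, \zeta)\mathcal{M}_H(\bn)\big| \ll H (\log H)^{\alpha - 1 - c}.\]
\end{thm}

\begin{rmk}\label{rmk:SD}
The Selberg--Delange method \cite[Chapter II.5]{Te}, applied with Artin $L$-functions, gives $\sum w^{\bn}\mathcal{M}_H(\bn) = (c_w + o(1)) H (\log H)^{\alpha - 1}$ locally uniformly for complex $w$, with $c_w > 0$ for positive $w$. Under the weights $w^{\bn}\mathcal{M}_H(\bn)$, the $n_\tau$ are therefore asymptotically independent Gaussians with mean and variance of order $\log\log H$. The residue of $\bn$ modulo any fixed integer is asymptotically uniform and independent of these Gaussians.

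So, on average over the profiles in a polyhedral cone, the only classes contributing to $\beta$ are those in
\[\cB_E = \{b \in \Br_E : b(\tau) = 0 \text{ for all } \tau \in \mathcal{T}\}.\]
This is the group of all $b$ such that $r_b$ vanishes on the pairs with type in $\mathcal{T}$. Hence it does not change when $K$ is enlarged.
\end{rmk}

\section{Selmer groups in twist families}\label{sec:sel}
In this section we assume Theorem \ref{thm:count}.

\subsection{Moments}
\begin{notat}
Take $\Phi \ne 1$ to be an $\ell$-group and $\mathcal{I} \subseteq \Phi \setminus \{1\}$ to be a generating set stable under conjugation and invertible powers. Put $E_0 = \Phi \times \Gamma$, and allow the types with first coordinate in $\mathcal{I}$. Fix the local classes $\zeta$ of some lift with allowed types. Take $\X$ to be the set of surjective lifts with allowed types and these local classes. We regard them as homomorphisms $\chi\colon G_F \to \Phi$.

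Reciprocity gives $b(\zeta) = 0$ for $b \in \cB_{E_0}$. So the number $\#\X(H)$ of elements of height at most $H$ is asymptotic to a positive multiple of $\sum \mathcal{M}_H(\bn)$. For $100\%$ of $\chi$ every allowed type occurs, and then the inertia groups outside $\Sigma_0$ generate $\Phi$. In particular, enlarging $K$ changes $\X$ only by a set of density zero.
\end{notat}

A \emph{decorated module} is a finite $\Phi \times G_F$-module $T$, unramified outside $\Sigma_0$, with a group $Z_v(T)$ of local cocycles for each place $v$ and local twist $\chi_v$. These groups must contain the coboundaries and be compatible with conjugation. For $p \notin \Sigma_0$ and $\chi_p$ unramified, $Z_p(T)$ must consist of the unramified cocycles. For $\chi_p$ ramified and $K$ large, whether $\psi \in Z_p(T)$ must depend only on the type of the local lift $(\psi, \chi_p)$ to $T \rtimes E_0$. Submodules, quotients and duals inherit decorations.

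Write $Z(T, \chi)$ for the group of global cocycles lying in every $Z_v(T)$. For $\chi_p$ of type $\tau$, put
\[t_\tau(T) = |Z_p(T)|/|T|, \qquad t^{\bn}(T) = \prod_\tau t_\tau(T)^{n_\tau}.\]

\begin{ex}\label{ex:dec}
Take $N$ to be a $\Phi \times G_F$-module that is cofree of finite corank over $\Z_\ell$ and unramified outside $\Sigma_0$, with local conditions at $\Sigma_0$. At $p \notin \Sigma_0$, impose the maximal divisible subgroup of $H^1_{\mathrm{ur}}(F_p, N^\chi)$. This is the condition used in both of our theorems.

Every finite submodule $T$ is then decorated. To see this, take $x$ and $y$ to be inertia and Frobenius, and take $N^+$ to be the maximal divisible subgroup of $N^x$. The condition says that
\[(\psi(x), \psi(y)) \in \big((x - 1)a,\ (y - 1)a + N^+\big) \quad\text{for some } a \in N.\]
As $N = N^+ + (x - 1)N$, we may take $a \in (x - 1)N$. Then $a$ is killed by $|T||\Phi|$, so the condition involves only a finite level of $N$.
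\end{ex}

Fix a decorated module $T_0$. Choose a field $K_0$ that splits it and is large enough for its decoration. Take $K$ to contain $\mu_{|T_0||\Phi|}$ and every abelian extension of $K_0$ of exponent dividing $|T_0|$ that is unramified outside $\Sigma_0$.

Take $E$ to be a subgroup of $T_0 \rtimes E_0$ mapping onto $E_0$, and put $T = E \cap T_0$. Allow the types of $E$ that lie over allowed types and satisfy the decoration. Take $t_\tau(E)$ to be $|T|^{-1}$ times the number of allowed lifts to $E$ of a local twist of type $\tau$. It is $0$ or $t_\tau(T)$. Call $E$ \emph{balanced} if every $t_\tau(E)$ is $1$ and the allowed types generate $G = \ker(E \to \Gamma)$. In that case, put
\begin{equation}\label{eq:cE}
c_E = \frac{|IG|\,|\cB_E|}{|I\Phi|\,|\cB_{E_0}|} \cdot \frac{\#\{(\phi_v)_{v \in \Sigma_0}\}}{|T|^{|\Sigma_0|}}.
\end{equation}
The tuples counted are the lifts to $E$ of fixed representatives of the $\zeta_v$ that satisfy the decoration and pair to zero with $\cB_E$.

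\begin{prop}\label{prop:mom}
Take $\mathcal{P}$ to be a polyhedral cone of profiles on which $t^{\bn}(T) \le 1$ for all submodules $T$ of $T_0$. Take $\X'$ to be the set of twists with profile in $\mathcal{P}$ in which every allowed type occurs. Then $\X'$ has a density $\delta'$, and
\[\lim_{H \to \infty} \frac{1}{\#\X(H)} \sum_{\chi \in \X'(H)} |Z(T_0, \chi)| = \delta' \sum_{E \textup{ balanced}} c_E.\]
The term $E$ counts the pairs $\phi = (\psi, \chi)$ with image $E$. The limit still exists if we also prescribe the local classes of $\phi$ at $\Sigma_0$ and a residue class for its profile.
\end{prop}
\begin{proof}
Take $E$ to be the image of a pair $\phi$. The inertia groups outside $\Sigma_0$ generate $\Phi$. So the largest subextension of $K_0(\phi)/K_0$ unramified outside $\Sigma_0$ has a subquotient of $T_0$ as its Galois group, and it lies in $K$. Hence these inertia groups generate $G$. Every $t_\tau(E)$ is positive, since every type occurs in $\chi$.

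Apply Theorem \ref{thm:count} to $E$, giving the weight $1/t_\tau(E)$ to each allowed type over $\tau$. The weighted masses then push forward exactly to the masses $\mathcal{M}_H(\bn)$ for $E_0$. To undo the weights, we multiply by $t^{\bn}(T)$, which is at most $1$ on $\mathcal{P}$. If this factor is not identically $1$, it tends to $0$ in probability on $\mathcal{P}$ by Remark \ref{rmk:SD}. Otherwise $E$ is balanced, and the same remark evaluates the limit.
\end{proof}

\subsection{The proof of Theorem \ref{thm:rank}}
Take $\Sigma_0$ to contain the bad places of $A$. By Faltings' theorem, $V_\ell A \otimes \Q_\ell[\Phi]$ is semisimple. Take $V$ to be an irreducible $\Q_\ell[\Phi \times G_F]$-summand with $V^\Phi = 0$, and put
\[D = \End(V), \qquad d = \dim D, \qquad a = \dim \Hom_{\Phi \times G_F}\big(\textstyle\bigwedge^2 V, \Q_\ell(1)\big) \le d.\]
There are finitely many stable lattices $\Lambda \subset V$ up to scaling. We give $N = V/\Lambda$ the images of the Bloch--Kato conditions $H^1_f$.

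\begin{prop}\label{prop:first}
For each $N$, let $\X_N$ be the set of $\chi$ for which $N$ maximizes $\prod_p \#H^0(F_p, N^\chi)$, with $p \notin \Sigma_0$ running over the ramified primes. For each $k$, after removing a set of density zero from $\X_N$, we have
\[\limsup_{H \to \infty} \frac{1}{\#\X(H)} \sum_{\chi \in \X_N(H)} \#(\Sel N^\chi)[\ell^k] \ll k\,\ell^{ka},\]
with a constant independent of $k$.
\end{prop}
\begin{proof}
The groups $H^0(F_p, N^\chi)$ are finite, the local condition at $p$ is zero, and $t_\tau(T) = \#H^0(F_p, (N/T)^\chi)/\#H^0(F_p, N^\chi)$. So $t^{\bn}(T) \le 1$ on $\X_N$, and Proposition \ref{prop:mom} applies to $T_0 = N[\ell^k]$. Since $H^0(F, N^\chi) \subseteq N^\Phi$ is bounded, it suffices to show that $\sum c_E \ll k\,\ell^{ka}|T_0|$.

Every submodule $T$ of $T_0$ has bounded index in some $N[\ell^i]$, so there are $O(k)$ of them. The norm element of $\Phi$ kills $T_0/T$ and $T^\vee$. By inflation--restriction, $|\Phi|^2$ then kills $H^1(E_0, T_0/T)$ and $H^1(E_0, T^\vee)$. All the fields $K$ may be taken to be $\ell$-extensions of $F(A[\ell], \mu_{2\ell})$, so $E_0$ has boundedly many generators, and these two groups have bounded order. In particular, $O(|T_0/T|)$ subgroups $E$ correspond to each $T$.

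The Hochschild--Serre sequence for $T \subset \cE$ gives
\[|\cB_E|/|\cB_{E_0}| \le \#H^1(E_0, T^\vee) \cdot \#\Hom_{\Phi \times G_F}\big(\textstyle\bigwedge^2 T, \mu\big) \ll \ell^{ka},\]
as $T$ is a quotient of $\Lambda'/\ell^k\Lambda'$ for one of finitely many lattices $\Lambda'$. Also $|IG| \le |T||\Phi|$. The last factor of \eqref{eq:cE} is at most $\prod_{v \in \Sigma_0} |Z_v(N[\ell^i])|/|T| \ll \ell^{iu}$, where
\[u = \sum_{v \mid \ell} \dim H^1_f(F_v, V^\chi) - \sum_{v \mid \infty} \dim H^0(F_v, V^\chi).\]

It remains to check that $u = 0$. By Faltings' theorem, $V^\chi$ is cut out of $V_\ell A'$ by an idempotent of $\End(A') \otimes \Q_\ell$, where $A'$ is a Weil restriction of $A$. The two sums are the traces of this idempotent on the $\End(A')$-modules $\mathrm{Lie}\, A'$ and $\bigoplus_{v \mid \infty} H_1(A'(\overline{F}_v), \Q)^{G_v}$, tensored with $\Q_\ell$. These modules become isomorphic over $\mathbb{R}$, so they are isomorphic.
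\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rank} and Corollary \ref{cor:odd}]
Up to density zero, our extensions form finitely many families $\X$ with $\mathcal{I} = \Phi \setminus \{1\}$, and the two heights are proportional on each. Every $\chi$ lies in some $\X_N$. By Proposition \ref{prop:first}, the twists with $\dim H^1_f(F, V^\chi) > a$ have upper density $O(k\ell^{-k})$ for every $k$, hence density zero.

Now $H^1_f(F, V^\chi)$ is a vector space over $D$, so it vanishes for $100\%$ of $\chi$ unless $a = d$. If $a = d$, every invariant form on $V$ is alternating. The adjoint involution of $D$ is then trivial, so $D$ is a field. In this case $V \otimes \overline{\Q}_\ell$ is a sum of $d$ conjugate symplectic irreducible representations, and each has Selmer group of dimension at most $1$. The theorem follows by Shapiro's lemma.

For odd $\ell$, no nontrivial $\rho$ is self-dual, so the rank does not grow. Enlarge $\Sigma_0$ so that the finitely many torsion points of degree at most $|\Phi|$ are unramified outside it. For $100\%$ of $L$, no nontrivial subextension is unramified outside $\Sigma_0$, so the torsion does not grow either. For $P \in A(L)$, we get $|\Phi|P \in A(F)$. So $F(P)$ is unramified outside $\Sigma_0$ and equals $F$.
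\end{proof}

\subsection{The proof of Theorem \ref{thm:dist}}
Take $\Phi = \langle\xi\rangle$, and take $\mathcal{I}$ to be its set of generators. The product in \eqref{eq:fav} is $t^{\bn}(T)$, so the favored profiles form a polyhedral cone $\mathcal{P}$. We use two facts from \cite[Proposition 2.5, Theorem 2.6]{Smi2}: we have $\#\Sel^\omega N^\chi \gg \max_T t^{\bn}(T)$, and the ratio of the two sides has bounded moments of every order.

By the first fact and Remark \ref{rmk:SD}, $r_\omega$ tends to infinity in probability on the twists that are not favored. So we may restrict to favored twists and assume that they have positive density. Then $\mathcal{P}$ has nonempty interior.

\begin{proof}[Proof of (2)]
If $f$ is a coordinate projection on a power of $N$, or multiplication by $\omega$, then $t_\tau(T) \le t_\tau(T \cap \ker f)\, t_\tau(fT)$. By induction, $t^{\bn}(T) \le 1$ on $\mathcal{P}$ for every finite submodule $T$ of a power of $N$. Apply Proposition \ref{prop:mom} to $T_0 = \bigoplus_i N[\omega^{j_i}]$, and divide by the number $|T_0|/|T_0^{\Phi \times G_F}|$ of coboundaries. The twists missing a type contribute nothing, by the second fact and Cauchy--Schwarz.
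\end{proof}

For (1), we use decorated modules that are killed by $\omega$, and we ignore their conditions at $\Sigma_0$. Call such an $A$ \emph{semistable} if $t(A) \equiv 1$ and $t^{\bn}(A') \le 1$ on $\mathcal{P}$ for all submodules $A'$. Call it \emph{stable} if moreover $A \ne 0$ and no proper nonzero $A'$ has $t(A') \equiv 1$. The function $t$ is multiplicative in exact sequences and inverted by duality. So $N[\omega]$ has a filtration with stable quotients, and duals of stable modules are stable.

A nonzero morphism $f\colon A \to A'$ of stable modules is an isomorphism of decorated modules, because
\[1 \le t^{\bn}(A/\ker f) \le t^{\bn}(\operatorname{im} f) \le 1 \quad\text{on } \mathcal{P}.\]
Choose $A_1, \dots, A_h$ representing the stable factors of $N[\omega]$ up to isomorphism and duality. Then $\End A_i$ is a finite field $\mathbb{F}_{q_i}$. Write $S_\chi(A)$ for the Selmer group of $A$ with no conditions at $\Sigma_0$. By the Greenberg--Wiles formula, $r_\omega(N^\chi)$ is bounded in terms of the $\dim S_\chi(A_i)$.

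A class $b \in H^2(A \rtimes P, \mu)$ that is trivial on $P$ has an alternating commutator pairing on $A$. Given $G_v \to P$, the map $\psi \mapsto \inv_v \psi^* b$ is a quadratic function on $H^1(G_v, A)$. Up to sign, its bilinear form is the cup product for the commutator pairing \cite[Proposition 2.9]{PR}. For each pairing on a subquotient $A$ of $N[\omega]$ that arises in this way with $P = G_F$, fix a class $b_0$ giving it. Enlarge $\Sigma_0$ and $K$ so that each $b_0$ lies in $\Br_{A \rtimes \Gamma}$. This only splits $\X$ into finitely many families, each having a density.

Fix $T_0$ as in the proof of (2), a balanced $E$, and local classes at $\Sigma_0$. We consider the pairs $\phi$ with these data, giving each the mass $1/\#\X(H)$. Take $S_E(A) \subseteq H^1(\cE, A)$ to be the finite group of classes that satisfy the decoration on every unramified or allowed local lift outside $\Sigma_0$. It embeds in $S_\chi(A)$ through $\phi$. Put $k_i = \dim_{\mathbb{F}_{q_i}} S_\chi(A_i)/S_E(A_i)$.

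Take $\mathcal{Q}_i$ to be the group of commutator pairings on $A_i$ of the classes in $\cB_{A_i \rtimes E}$. The associated quadratic functions vanish on the decoration, so these pairings are morphisms $A_i \to A_i^\vee$. Hence $|\mathcal{Q}_i| \le q_i$.

\begin{lem}\label{lem:growth}
For $e_1, \dots, e_h \ge 0$, the integral of $\prod_i q_i^{e_i k_i}$ converges as $H \to \infty$. The limit is $O\big(\prod_i q_i^{e_i(e_i - 1)/2} |\mathcal{Q}_i|^{e_i}\big)$, uniformly in the $e_i$.
\end{lem}
\begin{proof}
Put $B = \bigoplus A_i^{e_i}$, and apply Proposition \ref{prop:mom} to $T_0 \oplus B$. Take $E' \subseteq B \rtimes E$ to be a balanced subgroup mapping onto $E$, and put $B' = E' \cap B$. From $1 = t_\tau(E') \le t_\tau(B')$ and semistability, we get $t(B') \equiv 1$, and every allowed type of $E$ lifts to one of $E'$.

If $B' \ne B$, then $B/B'$ has a stable quotient, which must be some $A_i$. The corresponding linear combination of the components of the cocycle then lies in $S_E(A_i)$. So the tuples whose components are independent modulo the $S_E(A_i)$ are counted by the single term $E' = B \rtimes E$.

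The commutator pairing on $B$ of a class in $\cB_{E'}$ is a morphism $B \to B^\vee$ whose diagonal entries lie in the $\mathcal{Q}_i$. A class with zero pairing is the sum of a class in $\cB_E$ and the cup product with an element of $S_E(B^\vee)$. Also $|IB| = |B|/\#H^0(B^\vee)$. By \eqref{eq:cE}, the limiting integral of $\prod_i \prod_{j < e_i}(q_i^{k_i} - q_i^j)$ is
\[\ll \frac{\#H^0(B)\, |S_E(B^\vee)|}{\#H^0(B^\vee)\, |S_E(B)|} \cdot \frac{\lambda}{|B|^{|\Sigma_0|}} \prod_{A_i \cong A_i^\vee} q_i^{e_i(e_i - 1)/2} |\mathcal{Q}_i|^{e_i},\]
where $\lambda$ is the number of tuples of local cocycles at $\Sigma_0$ that can occur.

A factor $A_i \not\cong A_i^\vee$ contributes $O(1)^{e_i}$ to the two fractions. A self-dual factor contributes $O(1)$. Indeed, its local classes must span an isotropic subspace of $\bigoplus_{v \in \Sigma_0} H^1(G_v, A_i)$, and this group has order $\prod_{v \in \Sigma_0} \#H^0(G_v, A_i)^2$. We finish with the identity $q^{ek} = \sum_j \binom{e}{j}_q \prod_{j' < j}(q^k - q^{j'})$ and the bound $\binom{e}{j}_q \ll q^{j(e - j)}$.
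\end{proof}

\begin{lem}\label{lem:parity}
Suppose $|\mathcal{Q}_i| = q_i$. There is a subspace $Y_{\Sigma_0}$ of $\bigoplus_{v \in \Sigma_0} H^1(G_v, A_i)$ with the following property. Take $k_i'$ to be the $\mathbb{F}_{q_i}$-dimension of its preimage in $S_\chi(A_i)$. Then the parity of $k_i'$ depends only on the profile of $\phi$ modulo a fixed integer.
\end{lem}
\begin{proof}
Drop the index $i$. Choose $b \in \cB_{A \rtimes E}$, trivial on $\cE$, with nonzero commutator pairing. All $\mathbb{F}_q$-multiples of this pairing are alternating, so $\mathbb{F}_q$ is self-adjoint for it. Pulling $b$ back along any one $\phi$ shows that one of the classes $b_0$ has the same pairing.

Given $\phi$, take $\mathcal{H}$ to be the sum of the groups $H^1(G_v, A)$ over $\Sigma_0$ and the ramified primes. The classes $b$ and $b_0$ give quadratic functions $Q$ and $Q_0$ on $\mathcal{H}$ with the same bilinear form. By Poitou--Tate duality, the global classes unramified elsewhere form a Lagrangian subspace $X$. Both functions vanish on $X$.

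Take $Y_{\Sigma_0}$ to be the image of $S_\chi(A)$ for one fixed pair. Together with the decorations, it forms a Lagrangian $Y$ on which $Q$ vanishes. The image of $H^1(\Pi_{\Sigma_0}, A)$ at $\Sigma_0$, together with the unramified local classes, forms a Lagrangian $Y_0$ on which $Q_0$ vanishes. Up to a constant, $k'$ equals
\[\epsilon = \dim X \cap Y - \dim X \cap Y_0.\]

We use an argument of Klagsbrun, Mazur and Rubin \cite[\S 2]{KMR}. Take $X'$ to be another Lagrangian on which $Q$ vanishes. The pairing $(x + x', x_1 + x_1') \mapsto \langle x, x_1'\rangle$ on $(X + X') \cap Y$ is alternating, with kernel $X \cap Y + X' \cap Y$. It is the trace of an $\mathbb{F}_q$-bilinear form, which is alternating because the squares span $\mathbb{F}_q$. Counting dimensions gives
\[\dim X \cap Y + \dim X' \cap Y \equiv \dim X/(X \cap X') \pmod 2.\]
The same holds for $Q_0$ and $Y_0$. So $\epsilon \bmod 2$ is unchanged when $X$ is replaced by any Lagrangian on which both functions vanish.

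It therefore depends only on the isomorphism class of $(\mathcal{H}, Q, Q_0, Y, Y_0)$, and it is additive in direct sums. The summand at a ramified prime depends only on its type. So $(\bn, 1) \mapsto \epsilon \bmod 2$ extends to a homomorphism on the group generated by the vectors $(\bn, 1)$ that occur. Such a homomorphism is periodic.
\end{proof}

\begin{proof}[Proof of (1)]
Restrict to a residue class of profiles on which each $k_i'$ has fixed parity. By Proposition \ref{prop:mom}, all mixed moments of the $q_i^{k_i}$ and $q_i^{k_i'}$ converge, so every subsequential limit of their joint law has these moments. We claim that the moments determine the limit.

If $|\mathcal{Q}_i| < q_i$, the indicator of $k_i = c$ is a multiple of $\prod_{j \ge 0,\, j \ne c}(1 - q_i^{k_i - j})$. The coefficient of $q_i^{ek_i}$ in this product is $O(q_i^{-e(e + 1)/2})$. If $|\mathcal{Q}_i| = q_i$, then $k_i - k_i'$ is bounded. So the indicator of $(k_i, k_i') = (c, c')$ is a polynomial in $q_i^{k_i}$ times $\prod_j (1 - q_i^{k_i' - j})$, where $j \ge 0$ runs over the integers other than $c'$ of the same parity as $c'$. Here the coefficients are $O(q_i^{-e^2 + O(e)})$. By Lemma \ref{lem:growth}, the product of these expansions over $i$ can be integrated term by term. This proves the claim.

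Now sum over residue classes, local classes and $E$. We find that, on the set of favored twists with prescribed dimensions $\dim S_\chi(A_i)$, all mixed moments of the $\#\Sel^{\omega^j} N^\chi$ converge. These variables are bounded on that set, so their joint law converges. The case $T_0 = 0$ shows that the dimensions are tight, and (1) follows.
\end{proof}

\begin{proof}[Proof of (3)]
By (1), it suffices to show that the exponent of $\Sel N^\chi$ modulo its divisible subgroup is bounded in probability. This is invariant under isogeny, so we may work with one of the modules $N$ of Proposition \ref{prop:first} and with $\chi \in \X_N$. Take $\mathcal{O} = \End N$, an order in $D$.

Take $z$ to be an element of maximal order in the finite quotient, and suppose its order is at least $\ell^k$. Then $\mathcal{O}z$ has $\gg \ell^{kd}$ elements killed by $\ell^k$. If $a = d$, an alternating form on $V$ gives a skew-symmetric pairing on the quotient \cite{Fl}, with kernel of bounded exponent, for which $\mathcal{O}$ is self-adjoint. Twice this pairing vanishes on $\mathcal{O}z$. Choose $z'$ whose pairing with $z$ has maximal order. Then $\mathcal{O}z + \mathcal{O}z'$ has $\gg \ell^{2kd}$ elements killed by $\ell^k$.

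In both cases $\#(\Sel N^\chi)[\ell^k] \gg \ell^{k(a + 1)}$. By Proposition \ref{prop:first}, such twists have upper density $O(k\ell^{-k})$.
\end{proof}

\section{Presentations of Galois groups}\label{sec:pres}
\subsection{Local relators}\label{ssec:local}
We attach to each place $v$ a projective group $U_v$ mapping onto $G_v$, and an element $r_v$ normally generating the kernel $R_v$. They have the following property: \emph{whenever $U_v$ is lifted to an extension of $G_v$ by $\mu$, the image of $r_v$ is the invariant of the extension.}

For complex $v$, take $U_v = 1$. For real $v$, take $U_v$ to be free on a lift of complex conjugation, and take $r_v$ to be the square of that lift.

For finite $v$, local duality gives $H^2(G_v, Q) = Q/I_vQ$ for all pro-$\ell$ modules $Q$, where $I_v$ is the ideal $I$ of $\Lambda = \Z_\ell[[G_v]]$. So every class is a pushforward of the class $1 \in H^2(G_v, \Lambda)$. Take $U_v$ to be the projective Frattini cover of the corresponding extension by $\Lambda$. Then $R_v^{\mathrm{ab}} = \Lambda \oplus Q$, and we may choose this splitting so that the $Q$-component of the extension class vanishes. The Frattini property forces $Q = 0$. Take $r_v$ to lift $1 \in \Lambda$.

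In all cases, for a $G_v$-module $Q$, the values at $r_v$ of the cocycles in $Z^1(U_v, Q)$ make up $I_vQ$. The local Euler characteristic formula gives $\#Z^1(U_v, A) = |A|^{d_v}$. Here $d_v$ is $0$ for complex $v$, $1$ for real $v$, $2 + [F_v : \Q_\ell]$ for $v \mid \ell$, and $2$ otherwise. So $\sum_{v \in \Sigma} d_v = 2|\Sigma|$.

For $p \notin \Sigma_0$, we may instead use the free group on the standard generator $x_p$ and a Frobenius element $y_p$, with $r_p = r(x_p, y_p)$. The italicized property is checked on the cup product of a uniformizer with an unramified character. We fix the sign of the identification $\mu \cong \Q_\ell/\Z_\ell$ so that it holds.

\begin{lem}\label{lem:PT}
Take $\cF \to \Pi_\Sigma$ to be a surjection from a projective $\Gamma$-group, with kernel $R$, and lift $U_v$ to $\cF$ for each $v \in \Sigma$.
\begin{enumerate}
\item Every equivariant homomorphism $R \to \mu$ kills $\prod r_v$.
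\item We have $H^1(\Pi_\Sigma, \Hom(R, \mu)) = 0$.
\item Suppose $\prod r_v \in [R, R]$. Then any equivariant homomorphism $f$ from $R$ to a finite module $A$ that kills every $r_v$ extends to a cocycle on $\cF$ that is a coboundary on every $U_v$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) is the reciprocity law. The group in (2) embeds in $H^3(\Pi_\Sigma, \mu) = 0$ by Hochschild--Serre.

For (3), pushing out along $f$ gives an extension $\widetilde\Pi$ of $\Pi_\Sigma$ by $A$ with local sections $s_v$. This is a class in the compactly supported group $H^2_c(\Pi_\Sigma, A)$, which is dual to $H^1(\Pi_\Sigma, A^\vee)$ \cite[Chapter 5]{Ne}. We must show that it is zero. Take $c$ to be a cocycle for the extension, so $c = da$ on $\widetilde\Pi$ for the tautological cochain $a$. Given $\psi \in Z^1(\Pi_\Sigma, A^\vee)$, write $c \cup \psi = d\epsilon$. The pairing with $\psi$ is $\sum \inv_v s_v^*(a \cup \psi - \epsilon)$.

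The cocycle $a \cup \psi - \epsilon$ defines an extension of $\widetilde\Pi$ by $\mu$ in which the preimage of $A$ is abelian. Lift $\cF$ to it. The pairing is the image of $\prod r_v$, which is trivial.
\end{proof}

\subsection{The base presentation}
Call $\Sigma$ \emph{large} if it has $n \ge |\Gamma|$ elements, if it contains a prime with each Frobenius class in $\Gamma$, and if the primes over it generate the class group of $K$.

Fix a large $\Sigma$, and put $\Pi = \Pi_\Sigma$. Take $\cU$ to be the coproduct of the $U_v$ for $v \in \Sigma$, which is free of rank $2n$. Take $\mathcal{R} \subset \cU$ to be the normal closure of the $r_v$. The map $\cU \to \Pi$ is onto. Otherwise some cocycle with values in a simple module would vanish on its image, and would cut out a nontrivial unramified abelian extension of $K$ split at $\Sigma$.

\begin{prop}\label{prop:base}
There are a basis $z_1, \dots, z_n, u_1, \dots, u_n$ of $\cU$ and an element $W_0 \in (\prod r_v)[\mathcal{R}, \mathcal{R}]$ with the following properties. Take $\cF_\emptyset$ to be the free group on the $z_j$, viewed as the quotient of $\cU$ by the $u_j$.
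\begin{enumerate}
\item The group $\Pi$ is the quotient of $\cF_\emptyset$ by the $r_v$, and $W_0$ is trivial in $\cF_\emptyset$.
\item The images $a_j \in \Z_\ell[[\cF_\emptyset]]$ of the Fox derivatives $\partial W_0/\partial u_j$ form a basis of the right module $I$.
\end{enumerate}
\end{prop}
\begin{proof}
Take $M$ to be the quotient of $\bigoplus_v \Z_\ell[[\Pi]] \otimes_{G_v} R_v^{\mathrm{ab}}$ by the submodule generated by $\sum r_v$. It is the sum of a free module and the permutation modules $\Z_\ell[[\Pi/G_v]]$ for real $v$, so $H_1(\Pi, M(-1)) = 0$. Under any equivariant map $M \to \mu$, the invariants of the local extension classes sum to zero. By Poitou--Tate duality, these classes come from an extension $\widetilde\Pi$ of $\Pi$ by $M$. We get a surjection $\cU \to \widetilde\Pi$ taking $r_v$ to $r_v$.

Take $\cF_\emptyset$ to be the projective Frattini cover of $\widetilde\Pi$. Put $R = \ker(\cF_\emptyset \to \Pi)$ and $Q = \ker(R^{\mathrm{ab}} \to M)$. Lift $\cU$ to $\cF_\emptyset$; any lift is onto. By Lemma \ref{lem:PT}(1) and the vanishing of $H_1$, the element $\sum r_v$ lies in $Q \cap IR^{\mathrm{ab}} = IQ = \sum_v I_vQ$. After changing the lifts of the $U_v$ by cocycles valued in $Q$, we get $\prod r_v \in [R, R]$.

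The $r_v$ now generate a complement to $Q$ in $R^{\mathrm{ab}}$. If $Q$ had a simple quotient, Lemma \ref{lem:PT}(3) would give a cocycle whose zero set is a proper subgroup of $\cF_\emptyset$ mapping onto $\widetilde\Pi$. So $Q = 0$. Hence $\mathcal{R}$ maps onto $R$, and we may choose $W_0$.

The global Euler characteristic formula gives
\[\#Z^1(\cF_\emptyset, A) = |A| \cdot \frac{|A|^{[F : \Q]}}{\prod_{v \mid \infty} |A^{G_v}|} \cdot \#\Hom_\Pi(M, A) = |A|^n.\]
So $\cF_\emptyset$ is free on $n$ elements $z_j$. By Gasch\"utz's lemma, $(z_1, \dots, z_n, 1, \dots, 1)$ lifts to a basis of $\cU$. This proves (1).

Put $\Lambda = \Z_\ell[[\cF_\emptyset]]$ and $\mathfrak{r} = \ker(\Lambda \to \Z_\ell[[\Pi]])$. The values $\theta(W_0)$ for $\theta \in Z^1(\cU, \Lambda)$ form a right ideal $J$. It is generated by the $a_j$, since cocycles inflated from $\cF_\emptyset$ kill $W_0$. Modulo $\mathfrak{r}$, it is generated by the $I_v$, so $J + \mathfrak{r} = I$.

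The cocycle that is $g \mapsto g - 1$ on $U_v$ and zero on the other factors has $\theta(W_0) \equiv r_v - 1 \bmod \mathfrak{r}^2$. The elements $r_v - 1$ generate the right module $\mathfrak{r}/I\mathfrak{r}$. So $I = J + I\mathfrak{r}$, and $J = I$ by Nakayama's lemma. As $I$ is free of rank $n$, we get (2).
\end{proof}

\subsection{Adding primes}
\begin{defn}
Given a finite ordered set $S$, take $\cF_S = \cN_S \rtimes \cF_\emptyset$ to be free on the $z_j$ and on elements $x_s$, for $s \in S$, that map trivially to $\Pi$. A \emph{datum} is a tuple $D = (u_j, y_s) \in \cN_S^n \times \cF_S^S$. We write $\bar y$ for the image of $(y_s)$ in $\cF_\emptyset^S$. The datum is a \emph{solution} if
\[W(D) := W_0(z, u) \prod_{s \in S} r(x_s, y_s) = 1.\]
The same words apply in any quotient $\cN \rtimes \cF_\emptyset$ of $\cF_S$.

If $S$ consists of primes outside $\Sigma$, a \emph{presentation} is a solution together with a surjection $\cF_S \to \Pi_{\Sigma \cup S}$ over $\Pi$ such that the following hold. Each $U_v$, mapped to $\cF_S$ through $(z, u)$, induces a decomposition map at $v$. Each pair $(x_p, y_p)$ maps to the standard generator and a Frobenius element at a prime over $p$. The kernel is normally generated by the $r_v$ for $v \in \Sigma \cup S$.
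\end{defn}

\emph{Deleting} an index $s$ means setting $x_s = 1$ and forgetting $y_s$. It takes presentations to presentations.

\begin{lem}\label{lem:unif}
Take $B \subseteq \cN$ to be a normal subgroup of $\cN \rtimes \cF_\emptyset$. If $D$ is Haar distributed on a coset of $B^{n + |S|}$, then $W(D)$ is Haar distributed on a coset of $IB$.
\end{lem}
\begin{proof}
Put $B_1 = B$ and $B_{i + 1} = [B_i, \cN]$. The chain $IB_1 \supseteq B_2 \supseteq IB_2 \supseteq \cdots$ has trivial intersection. Multiplying the $u_j$ by $\delta_j \in B_i$ changes $W$ by $\sum a_j\delta_j$ modulo $B_{i + 1}$, and this is an arbitrary element of $IB_i/B_{i + 1}$. Multiplying the $y_s$ by $\delta_s \in B_i$ changes $W$ by $\sum [\delta_s, x_s]$ modulo $IB_{i + 1}$, and this is an arbitrary element of $B_{i + 1}/IB_{i + 1}$. Both operations preserve Haar measure.
\end{proof}

So a coset modulo $B$ contains a solution exactly when $W(D) \in IB$. For fixed $\bar y$, the lemma also shows that the solutions carry a probability measure $\nu_{\bar y}$ giving each coset modulo an open $B$ the mass
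\begin{equation}\label{eq:nu}
[\cN : B]^{-n - |S|} \cdot [I\cN : IB] \cdot \mathbf{1}_{W(D) \in IB}.
\end{equation}

\begin{prop}\label{prop:add}
Choose a presentation for $S$, a new prime $p$, and any $y^0 \in \cF_S$ mapping to a Frobenius element at $p$. There is a presentation for $S \cup \{p\}$ in which setting $x_p = 1$ recovers the given presentation and takes $y_p$ to $y^0$.
\end{prop}
\begin{proof}
Put $\cF = \cF_{S \cup \{p\}}$, $\Pi' = \Pi_{\Sigma \cup S \cup \{p\}}$, and $\mathcal{K} = \ker(\cF \to \cF_S)$. Lifting the decomposition maps to $\Pi'$ defines a surjection $\cF \to \Pi'$, with kernel $R'$. Since $\mathcal{K}$ maps onto the normal closure of inertia at $p$, we may choose a datum with the required images in both $\cF_S$ and $\Pi'$. Then $W \in B := \mathcal{K} \cap R'$. The quotient $R'/B$ is the kernel $R$ of the given presentation, a free pro-$\ell$ group.

Take $f\colon B \to \mu$ to be an equivariant homomorphism killing $[R', \mathcal{K}]$. Its extensions to $R'$ form a torsor under $\Hom(R, \mu)$ on which $\Pi_{\Sigma \cup S}$ acts. By Lemma \ref{lem:PT}(2), one of them is equivariant. So $f(W) = 0$ by Lemma \ref{lem:PT}(1), and we conclude that $W \in [R', \mathcal{K}] \cdot IB$.

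The commutator $R \times \mathcal{K} \to B/IB$ is bilinear and equivariant. Hence $W \equiv \prod_{v \in \Sigma \cup S} [r_v, k_v]$ modulo $IB$ for some $k_v \in \mathcal{K}$. Conjugate the image of the local group at $v$ by $k_v$. This puts $W$ in $IB$. It also moves the $z_j$ and $x_s$, but only by elements of $\mathcal{K}$, so the new elements and $x_p$ are again a basis of $\cF$. We pass to this basis, and use Lemma \ref{lem:unif} to correct the datum to a solution.

It remains to check that the $r_v$ normally generate $R'$. Take $f$ to be an equivariant map from $R'$ to a simple module that kills them, and extend it to a cocycle $\theta$ by Lemma \ref{lem:PT}(3). Each $x_s$ acts trivially on the module, so $\theta(x_s) = 0$, and $\theta$ factors through $\cF_\emptyset$. It kills the $r_v$, so it factors through $\Pi$. Hence $f = 0$.
\end{proof}

\section{Equidistribution in grids}\label{sec:equi}
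\begin{defn}
A \emph{grid} over a large $\Sigma$ is a product $X = \prod_{s \in S} X_s$ of disjoint finite sets of primes outside $\Sigma$, each with a single Frobenius class in $\Gamma$. It is \emph{$(M, \epsilon)$-regular} if every $|X_s| \ge 1/\epsilon$ and the following holds for all but a proportion $\epsilon$ of the pairs $\bp, \bp' \in X$.

Choose $s \in S$. Take $L \supseteq K$ to be any Galois extension of $F$ of degree at most $M$ that is unramified outside $\Sigma$ and the coordinates of $\bp$ and $\bp'$ with index other than $s$. Then the Frobenius classes of $X_s$ are equidistributed, to within $\epsilon$ in total variation, in the preimage in $\Gal(L/F)$ of their class in $\Gamma$.
\end{defn}

\begin{ctn}\label{ctn:random}
Build a presentation for $\bigcup X_s$ one prime at a time, taking the sets $X_s$ in order. At each step, take $y^0$ to be a Haar random lift of a Haar random conjugate of Frobenius, and make any measurable choice in Proposition \ref{prop:add}. At the end, multiply each $y_p$ by an independent Haar random power of $x_p$.

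Deleting the primes outside $\bp \in X$ gives a solution $D(\bp)$ in $\cF_S$. After the index $s$ is deleted, $D(\bp)$ no longer depends on $p_s$. We write $\EE$ for the mean over $\bp$ and the random choices.
\end{ctn}

A \emph{coloring} is a homomorphism $\pi\colon \cF_S \to \cF_\cC$ that fixes $\cF_\emptyset$ and takes $\cN_S$ to $\cN_\cC$. It has \emph{multiplicity $M$} if each generator $x_c$ is the image of at least $M$ of the $x_s$. A \emph{test function of complexity $M_0$} is a function $f$ on data, with $|f| \le 1$, that depends only on the image of $\pi D$ in a quotient of $\cF_\cC$ of order at most $M_0$.

\begin{thm}\label{thm:equi}
Given $M_0 \ge |\cC| + |\Gamma|$, there is $M$ such that, for every $(M, \epsilon)$-regular grid, every coloring of multiplicity $M$, and every test function $f$ of complexity $M_0$,
\[\big|\EE f(D) - \EE\, \nu_{\bar y}(f)\big| \le M^{n + |S|} \epsilon^{1/M}.\]
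Here $\nu_{\bar y}$ is the measure on solutions in $\cF_\cC$.
\end{thm}

In this section, ``bounded'' means bounded in terms of $M_0$. In particular, the bounds are independent of $\Sigma$ and $S$.

\subsection{Frequencies}
Write $\gamma_k$ for the lower central series of the relevant group $\cN$, and put $L_k = \gamma_k/\gamma_{k + 1}$. Say that $f$ has \emph{level $m$} if it is unchanged when the $y_s$ are multiplied by elements of $\gamma_{m + 1}$ and the $u_j$ by elements of $\gamma_{m + 2}$. Every test function has a bounded level, and we induct on it. On solutions, $\bar y$ determines the $u_j$ modulo $\gamma_2$, by Proposition \ref{prop:base}(2). This settles the case $m = 0$.

So take $m \ge 1$, and take $Q$ to be the quotient through which $f$ factors. We may assume that $\gamma_{m + 2}$ is trivial in $Q$. Take $d = m + 1$, or take $d = m$ if $m \ge 3$. Multiply the $y_s$ on the right by $\delta_s \in \gamma_{d - 1}$ and the $u_j$ by $\delta_j \in \gamma_d$. In the abelian group $\gamma_d/\gamma_{m + 2}$, we have
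\begin{equation}\label{eq:var}
\delta W := W(D\delta)W(D)^{-1} = \sum_j b_j\delta_j + \sum_s b_s[x_s, \delta_s].
\end{equation}
Here $b_j \in I$ is the value of $(\partial W_0/\partial u_j)u_j$ at $D$, and
\[b_s = -w_s y_s (x_s^{1/\kappa(y_s)} - 1)/(x_s - 1),\]
where $w_s$ is the part of $W(D)$ preceding the factor indexed by $s$. So $b_s$ is a unit with $\kappa(b_s) = -1$, and $b_j$ reduces to $a_j$ over $\cF_\emptyset$. By Nakayama's lemma, the $b_j$ and the $b_s(x_s - 1)$ form a basis of the right ideal $I$ of $\Z_\ell[[\cF_S]]$.

\begin{defn}
Take $A$ to be the image of $\gamma_d$ in $Q$, and take $\mu'$ to be the $|Q|$-torsion of $\mu$. A \emph{frequency of depth $d$} consists of
\begin{itemize}
\item an action of $\cF_S$ on $\tA = \mu' \times A$ making it an extension of $A$ by $\mu'$, and
\item homomorphisms $\{x_s, \cdot\}$ from the subquotient $\gamma_{d - 1}/\gamma_{m + 1}$ of $Q$ to $\tA$, lifting $[x_s, \cdot\,]$, with $\{x_s, a\} = (x_s - 1)(0, a)$ for $a \in A$.
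\end{itemize}
\end{defn}

There are $O(1)^{n + |S|}$ frequencies. Take $\Omega$ to be the finite abelian group of tuples $\delta$ in $Q$, with the $\delta_s$ taken modulo $\gamma_{m + 1}$. A frequency and a datum define a character
\begin{equation}\label{eq:lambda}
\lambda_D(\delta) = \pr_\mu\Big(\sum_j b_j(0, \delta_j) + \sum_s b_s\{x_s, \delta_s\}\Big)
\end{equation}
of $\Omega$. For fixed $D$, this is a bijection from frequencies to characters. Indeed, an action on $\tA$ is the same as a homomorphism $I \otimes_{\cF_S} A \to \mu'$. By the basis above, it corresponds to the restriction of $\lambda_D$ to $A^{n + |S|}$. Since $b_s$ is a unit, $\lambda_D$ then determines $\{x_s, \cdot\}$.

The group $\cN_S$ acts trivially on $\tA$ if $d = m + 1$, and $\gamma_2$ does so if $d = m$. Hence $\lambda_{D\delta} = \lambda_D$. Define $f_{\tA}(D)$ to be the mean of $f(D\delta)e(-\lambda_D(\delta))$ over $\Omega$. Then
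\[f = \sum_{\tA} f_{\tA}, \qquad f_{\tA}(D\delta) = e(\lambda_D(\delta)) f_{\tA}(D).\]
Each $f_{\tA}$ factors through a bounded quotient of $\cF_S$. In depth $m + 1$, the character $\lambda_D$ depends only on $\bar y$, so $f_{\tA}$ is again a test function. For $m \ge 3$, it is the sum of the components of depth $m$ whose frequencies extend $\tA$.

Given a frequency, take $\Delta$ to be a bounded quotient of $\cF_\emptyset$ through which its maps to $\Gamma$, $Q$ and $\operatorname{Aut}\tA$ factor. For a set $J$, take $\cN_J^\Delta$ to be the free pro-$\ell$ group on the \emph{letters} ${}^g x_i$, with $g \in \Delta$ and $i \in J$. Its graded Lie algebra is free on the letters. If $J$ is bounded, there are only boundedly many possibilities for $\cN_J^\Delta \rtimes \Delta$ and for the homomorphisms to $\tA$ defined below. So each of them factors through a bounded quotient of this group.

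Call a frequency of depth $m + 1$ \emph{split} if there is an equivariant homomorphism $\sigma\colon L_{m + 1}(\cN_\cC) \to \tA$ with $\sigma[\pi x_s, \eta] = \{x_s, \eta\}$ for all $s$ and $\eta$.

\begin{lem}\label{lem:split}
If $\tA$ is split, then $f_{\tA}$ agrees on solutions with a test function of level $m - 1$ and bounded complexity. Otherwise $\nu_{\bar y}(f_{\tA}) = 0$.
\end{lem}
\begin{proof}
In the split case, $\lambda_D(\delta) = \pr_\mu \sigma(\delta W)$, since $I$ kills $\mu'$. The defining formula shows that $\sigma$ factors through $\cN_\cC^\Delta$, so it is defined on the image of $\gamma_{m + 1}$ in a bounded quotient of $\cF_\cC/\gamma_{m + 2}$. Multiply $f_{\tA}(D)$ by $e(-\pr_\mu \sigma(W(\pi D)))$ if $W(\pi D)$ lies in this image, and by $0$ otherwise. The result has level $m - 1$.

For the second claim, put $B = \ker(\cN_\cC \to Q)$. Multiplying the $y_s$ by $\gamma_{m + 1}$ moves $W$ through all of $\gamma_{m + 2}/I\gamma_{m + 2}$. So \eqref{eq:nu} shows that $\nu_{\bar y}(f_{\tA})$ is a multiple of the Haar integral of $f_{\tA}$ over the set where $W \in IB \cdot \gamma_{m + 2}$. This set is invariant under every $\delta$ with $\delta W = 0$ in $L_{m + 1}$.

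If the integral is nonzero, then $\lambda_D$ kills these $\delta$. As $\delta \mapsto \delta W$ is onto $L_{m + 1}$, the expression in parentheses in \eqref{eq:lambda} defines a homomorphism $\sigma$ on $L_{m + 1}$. It commutes with $I$, because the $b_j$ generate $I$ over $\cF_\emptyset$. So it is a splitting.
\end{proof}

\subsection{The algebra of nonsplit frequencies}
Choose $V \subseteq S$ of size $d$, with last element $t$. Map $\cF_S$ to $\cN^\Delta_{V \sqcup \cC} \rtimes \Delta$ by keeping $x_s$ for $s \in V$ and applying $\pi$ to the other $x_s$. For $V' \subseteq V$, take $B_{V'}$ to be the group of elements of $\cN^\Delta_{V \sqcup \cC}$ killed by the deletion of any one index in $V'$. The multigrading of the free Lie algebra shows that $B_{V'} \subseteq \gamma_{|V'|}$, and that its image in $L_{|V'|}$ is the multilinear part $L_{V'}$.

The right-normed brackets that end in a letter with index $t$ form a basis of $L_V$. So the brackets give an isomorphism
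\begin{equation}\label{eq:basis}
\bigoplus_{s \in V \setminus t}\ \bigoplus_{g \in \Delta} L_{V \setminus s} \xrightarrow{\ \sim\ } L_V, \qquad \eta \mapsto {}^g[x_s, \eta].
\end{equation}

\begin{defn}
A frequency of depth $d$ is \emph{detected} on $V$ if there are an equivariant homomorphism $\sigma\colon B_V \to \tA$, lifting the map to $A$ and trivial on $\gamma_{m + 2}$, and a nonzero homomorphism $\lambda^*\colon L_{V \setminus t} \to \mu'$, such that for all $s \in S$ and $\eta \in B_{V \setminus s}$,
\begin{equation}\label{eq:detect}
\{x_s, \eta\} - \sigma[x_s, \eta] = \begin{cases} \lambda^*(\eta) & \text{if } s = t, \\ 0 & \text{otherwise.}\end{cases}
\end{equation}
\end{defn}

The third case of the next lemma occurs only for $\ell = 2$. The quasi-Lie algebra in its proof was introduced by Levine \cite{Le}, and \eqref{eq:twist} is a group-theoretic form of the boundary twist of Conant, Schneiderman and Teichner \cite{CST}.

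\begin{lem}\label{lem:alg}
Suppose the coloring has sufficiently large bounded multiplicity. Then every nonsplit frequency of depth $m + 1$ satisfies one of the following.
\begin{enumerate}
\item It is detected on some set.
\item We have $m = 1$ and $\{x_s, x_s\} \ne 0$ for some $s$.
\item We have $m \ge 3$, and every frequency of depth $m$ extending it is detected on some set.
\end{enumerate}
\end{lem}
\begin{proof}
For each $V$ of size $m + 1$, use \eqref{eq:basis} to define $\sigma_V({}^g[x_s, \eta]) = g\{x_s, \eta\}$ for $s \ne t$. Unless (1) holds, this formula is also true for $s = t$. Assume this for all $V$.

Take $L^+$ to be the free quasi-Lie algebra on the letters of $\cN_\cC^\Delta$, defined by antisymmetry and the Jacobi identity alone. In it, $[[\eta, \eta], \eta'] = 0$ and $\eta \mapsto [\eta, \eta]$ is additive. So the free Lie algebra is the quotient of $L^+$ by the span of the squares $[\eta, \eta]$ of monomials.

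Given a monomial of degree $m + 1$, lift its letters to letters with distinct indices in $S$, and apply the relevant $\sigma_V$. The value is unchanged when one lift is altered. Indeed, \eqref{eq:basis} with that index in the role of $t$ computes the value from expressions that see the index only through $\pi$. So the value is independent of the lifts. Each defining relation of $L^+$ lifts to a single $L_V$, and we get an equivariant map $\sigma^+\colon L^+_{m + 1} \to \tA$. The same computation, with an arbitrary index $s$ in the role of $t$, gives
\[\{x_s, \eta\} = \sigma^+[\pi x_s, \eta] \quad\text{for all } s \in S \text{ and } \eta \in L_m.\]

As the frequency is not split, $m + 1 = 2k$ is even and $\sigma^+[\eta_0, \eta_0] \ne 0$ for some monomial $\eta_0$ of degree $k$. If $k = 1$, this gives (2). So suppose $k \ge 2$. We may take $\eta_0 = [a, \eta_1]$ with $a$ a letter.

Take a frequency of depth $m$ extending ours, and a set $V$ of size $m$. A square involves at most $k < m$ indices. So the image of $B_V \cap \gamma_{m + 1}$ in $L_{m + 1}$ lies in multidegrees where the quasi-Lie and Lie algebras agree, and we may define $\sigma = \sigma^+ \pi$ there. Extend $\sigma$ to $B_V$ by $\sigma({}^g[x_s, \eta]) = g\{x_s, \eta\}$ for $s \in V \setminus t$ and $\eta \in B_{V \setminus s}$.

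This is well defined. By \eqref{eq:basis}, any relation has every $\eta$ in $\gamma_m$, and there the two definitions agree. It is equivariant for $\Delta$ by construction, and for $x_s$ because $\sigma[x_s, \rho] = \{x_s, \rho\} = (x_s - 1)\sigma(\rho)$ for $\rho \in B_V$. So \eqref{eq:detect} holds for some $\lambda^*$. We must choose $V$ so that $\lambda^* \ne 0$.

Lift $a$ to a letter with index in $S$. Lift $\eta_1$ twice, to group commutators $g$ and $h$, so that all $2k - 1 = m$ indices are distinct. By the pigeonhole principle, we may arrange that corresponding indices of $g$ and $h$ have the same maps $\{x_s, \cdot\}$. Take $V$ to be this set of indices.

Suppose $\lambda^* = 0$. Then $\sigma$ is invariant under the automorphism exchanging the indices of $g$ with those of $h$. Put $g' = [a, g]$ and $h' = [a, h]$. Expanding ${}^a[g, h] = [g'g, h'h]$ modulo $\gamma_{m + 2}$ gives
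\begin{equation}\label{eq:twist}
[a, [g, h]] = \big([g, h'] + [g', h]\big) + \big([g', [g, h]] + [h', [g, h]]\big) + [g', h'].
\end{equation}
The map $\sigma$ kills the left side, since $\pi g = \pi h$. It kills each expression in parentheses, since the exchange takes one summand to the negative of the other. So $0 = \sigma[g', h'] = \sigma^+[\eta_0, \eta_0]$, a contradiction.
\end{proof}

\subsection{The proof of Theorem \ref{thm:equi}}
\begin{lem}\label{lem:box}
If $\tA$ is detected and $M$ is large enough, then $|\EE f_{\tA}(D)| \le O(1)^{n + |S|}\epsilon^{2^{-d}}$.
\end{lem}
\begin{proof}
Extend $\lambda^*$ by zero to the other multidegrees of $L_{d - 1}$. Choose a function $\theta$ of modulus $1$ on a bounded quotient of $\cF_{V \setminus t}$ with $\theta(y\eta) = \theta(y)e(\lambda^*(\eta))$ for $\eta \in \gamma_{d - 1}$. We view it as a function on $\cF_S$.

Choose a normal subgroup $O$ of $\cF_S$ of bounded index through whose quotient $f_{\tA}$, $\theta$ and $\sigma$ factor. Shrink it to be stable under the deletions of indices in $V$, and so that $W(D)$ modulo $O$ depends only on $D$ modulo $O$. We claim that, on solutions, $f_{\tA}(D)\theta(y_t)$ depends only on the $d$ data obtained from $D$ by deleting one index of $V$, taken modulo $O$.

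Suppose $D$ and $D\delta$ are solutions for which these agree. The deletions are commuting retractions. Dividing an entry of $\delta$ by its image under each deletion in turn changes it only modulo $O$. So we may assume that $\delta_j$ is killed by every deletion in $V$, and $\delta_s$ by every deletion in $V \setminus s$, at the cost of having only $W(D\delta) \in O$. Then \eqref{eq:var} and \eqref{eq:detect} give
\[\lambda_D(\delta) = \pr_\mu \sigma(\delta W) - \lambda^*(\delta_t) = -\lambda^*(\delta_t).\]
This proves the claim.

So $f_{\tA}(D(\bp))$ is a sum of $O(1)^{n + |S|}$ terms $\overline{\theta(y_t)}\prod_{s \in V} g_s(\bp)$, where $|g_s| \le 1$ and $g_s$ does not depend on $p_s$. Apply Cauchy--Schwarz once for each $s \in V$. The $2^d$-th power of the absolute value of the mean of such a term is at most
\[\EE_Y \big|\EE_{p \in X_t} \Theta_Y(y_p)\big|^2.\]
Here $Y$ consists of two random primes from $X_s$ for each $s \in V \setminus t$. The function $\Theta_Y$ on $\cF_Y$ is the product of $\theta^{\pm 1}$ over the $2^{d - 1}$ ways of deleting one prime from each pair, with alternating signs.

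The primes of $Y$ are distinct with probability $1 - O(\epsilon)$. Take $\eta$ to be a multilinear commutator in the first primes of the pairs with $\lambda^*(\eta) \ne 0$. It survives only one of the $2^{d - 1}$ deletions. So translation by $\eta$ multiplies $\Theta_Y$ by a constant other than $1$, and $\Theta_Y$ has mean zero on every fiber of $\cF_Y \to \Gamma$.

Condition on the choices made before $X_t$ in Construction \ref{ctn:random}. The images in $\cF_Y$ of the $y_p$, for $p \in X_t$, are then independent uniform lifts of the Frobenius classes. Averaging $\Theta_Y$ over these lifts gives a class function on a bounded quotient of $\Pi_{\Sigma \cup Y}$. By regularity, the displayed quantity has expectation $O(\epsilon)$.
\end{proof}

Decompose $f$ into its components of depth $m + 1$. By Lemma \ref{lem:split}, the split ones are handled by induction, and the others have mean zero for $\nu_{\bar y}$. In cases (1) and (3) of Lemma \ref{lem:alg}, their mean over the grid is bounded by Lemma \ref{lem:box}. In case (2) it is zero, since the law of $D$ is invariant under $y_s \mapsto y_s x_s$. This proves Theorem \ref{thm:equi}. \qed

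\section{The proof of Theorem \ref{thm:count}}\label{sec:grid}
\subsection{Lifts in a grid}
\begin{prop}\label{prop:grid}
Given $E$, there is $M$ such that the following holds. Take $X$ to be an $(M, \epsilon)$-regular grid over $\Sigma$. Assign a type to each index, so that every type used occurs at least $M$ times, and take $G_1 \subseteq G$ to be generated by their first coordinates. Fix local classes at $\Sigma$ and a surjection $\bar\phi\colon \Pi_\Sigma \to E/G_1$ over $\Gamma$.

Then the mean number of lifts of $\bar\phi$ to homomorphisms $\Pi_{\Sigma \cup \bp} \to E$ with these types and local classes is
\begin{equation}\label{eq:gridcount}
|IG_1| \sum_b \EE \prod_{v \in \Sigma \cup \bp} \frac{1}{|G_1|} \sum_{\phi_v} e(\inv_v \phi_v^* b) + O\big(M^{n + |S|}\epsilon^{1/M}\big).
\end{equation}
Here $b$ runs over $H^2(E \times_{E/G_1} \Pi_\Sigma, \mu)/H^2(\Pi_\Sigma, \mu)$, and $\phi_v$ runs over the local lifts of $\bar\phi$ with the prescribed type or class.
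\end{prop}
\begin{proof}
Put $P = E \times_{E/G_1} \cF_\emptyset$. A lift is a choice of images in $P$ for the $z_j$ and $x_s$ that kills the relators in $E$. Fix a choice of images compatible with the types, and take $\cC$ to consist of the most frequent value of $x_s$ for each type. These values normally generate the $\ell$-group $G_1$, so $\cF_\cC$ maps onto $P$. Our homomorphism therefore factors through a coloring of multiplicity $M/|G|$.

The condition that it be a lift with the prescribed local behavior is a test function. We apply Theorem \ref{thm:equi} and evaluate \eqref{eq:nu} for $B = \ker(\cF_\cC \to P)$. The five-term sequence shows that $(B \cap I\cN)/IB$ is dual to $H^2(P, \mu)$. Hence, when the relators are killed,
\[[I\cN : IB] \cdot \mathbf{1}_{W \in IB} = |IG_1| \sum_{b \in H^2(P, \mu)} e(W_b),\]
where $W_b$ is the value of $W$ in the extension of $P$ given by $b$. As the images of the $z_j$, $x_s$, $u_j$ and $y_s$ vary, each tuple of local lifts occurs exactly once.

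The kernel $R$ of $\cF_\emptyset \to \Pi_\Sigma$ is a subgroup of $P$ commuting with $G_1$. The law of $\bar y$ is invariant under $\bar y_s \mapsto \bar y_s\rho$ for $\rho \in R$. This changes $W_b$ by the commutator of $\rho$ and $x_s$ in the extension. So only those $b$ contribute for which the preimages of $R$ and $G_1$ commute.

For such $b$, the splittings of the extension over $R$ form a torsor under $\Hom(R, \mu)$ with an action of $\Pi_\Sigma$. By Lemma \ref{lem:PT}(2), $b$ is inflated from $P/R$. The kernel of inflation is the image of $H^2(\Pi_\Sigma, \mu)$, and for an inflated class $W_b$ is the sum of the local invariants.
\end{proof}

\subsection{Gridding}
We use the averaged Chebotarev theorem of Lemke Oliver and Smith \cite[Theorem 1.9]{LOS} in the following form. Given $M$, there are $c, C > 0$ and a set of \emph{exceptional} Galois extensions of $F$ of degree at most $M$ with these two properties.
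\begin{itemize}
\item Only $O(Y^{1/8})$ of them have product of ramified primes of norm at most $Y$.
\item If $L \ne F$ is any other Galois extension of degree at most $M$, then every faithful irreducible character of $\Gal(L/F)$ sums to $O(x\exp(-c\sqrt{\log x}))$ over the primes of norm at most $x$, for $x \ge (\log|\operatorname{disc} L|)^C$.
\end{itemize}
We also use the Siegel--Walfisz form of the Chebotarev theorem, which follows from \cite{LO}, \cite{St} and Siegel's theorem. For fields of bounded degree whose discriminant is at most a fixed power of $\log x$, it saves any power of $\log x$.

Fix a large set $\Sigma_1 \supseteq \Sigma_0$ over which every class in $\Br_E$ is defined, and fix a small $\delta > 0$. Call a prime \emph{small} if its norm is at most $\exp((\log H)^\delta)$. Sort the other primes into boxes, by Frobenius class in $\Gamma$ and by norm intervals of ratio $1 + (\log H)^{-C_1}$. The squarefree ideals with given small primes and one prime from each of a given list of distinct boxes form a grid.

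An ideal with $j$ prime factors contributes $O(1)^{j + 1}$ to either count in Theorem \ref{thm:count}. By Cauchy--Schwarz, we may discard any set of $O(H(\log H)^{-C'})$ ideals once $C'$ is large. Taking $C_1$ large, we discard the ideals with more than $C_1\log\log H$ prime factors, those with two primes in a box, and those whose grid contains an ideal of norm greater than $H$.

Take a remaining grid, and assign a type in $\mathcal{T}$ to each of its indices and small primes. Take $M$ as in Proposition \ref{prop:grid}. Fix the primes at those indices whose type occurs at fewer than $M$ indices. This cuts the grid into subgrids over sets $\Sigma$ consisting of $\Sigma_1$, the small primes and the fixed primes. Put $\epsilon = (\log H)^{-C_2}$, with $C_2$ so large that the errors in \eqref{eq:gridcount} are negligible in total.

We check that almost all subgrids are regular. Take $\mathfrak{d}$ to run over the products of ramified primes outside $\Sigma_1$ of the exceptional fields, with $N\mathfrak{d} > (\log H)^{C_3}$. Call an ideal \emph{suspect} if it shares with some $\mathfrak{d}$ a factor of norm at least $N\mathfrak{d}^{1/2}$. There are $O(H(\log H)^{-C_3/4})$ suspect ideals of norm at most $H$. If neither $\bp$ nor $\bp'$ gives a suspect ideal, then every exceptional subfield of a field in the definition of regularity has discriminant $(\log H)^{O(1)}$. The two forms of the Chebotarev theorem then give the required equidistribution. So a subgrid is regular if at most a proportion $\epsilon/2$ of its points are suspect. For $C_3$ large, the other subgrids are negligible by Markov's inequality.

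Suppose first that every type in $\mathcal{T}$ occurs at $M$ or more indices, so that $G_1 = G$. The mean in \eqref{eq:gridcount} factors over the indices. If $b \notin \Br_E$, then $r_b(x, \cdot)$ is nontrivial on $G_K$ for the first coordinates $x$ of some type. The pairing $r_b$ on $G \times G_K$ cuts out a field of degree at most $|E|$, so the factor at an index of that type is $O(\epsilon)$. There are only $O(1)^n$ classes $b$, so these terms are negligible. By Definition \ref{defn:Br}, the classes in $\Br_E$ contribute exactly $\beta(\bn, \zeta)\prod_p m_p(\tau_p)$.

Suppose instead that some $\tau_0 \in \mathcal{T}$ occurs at fewer than $M$ indices. There are $O(1)^n$ choices for the surjection $\bar\phi$ and for $b$. Bound each exponential in \eqref{eq:gridcount} by $1$, and apply regularity to the field cut out by $\bar\phi$. Up to a negligible error, the mean number of surjective lifts is $O(C_4^{j}\prod_p m_p(\tau_p))$. Here $j$ is the number of small primes, and $C_4$ does not depend on $\delta$. The predicted count obeys the same bound.

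At the cost of a factor $2^M$, we may halve the weight of $\tau_0$ at the primes that are not small. The standard upper bound for sums of nonnegative multiplicative functions \cite[Chapter III.3]{Te} then bounds the total contribution of this case by
\[O\big(H(\log H)^{\alpha - 1 - w_{\tau_0}|\tau_0|/(2|E|) + O(\delta)}\big).\]
Taking $\delta$ small proves Theorem \ref{thm:count}. \qed

\end{document}
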